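\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs,array}
\let\mathcal\mathscr

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\C{{\bf C}}
\def\P{{\bf P}}
\def\hk{hyperk\"ahler}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\gs{\mathfrak{s}}
\def\gm{\mathfrak{m}}
\def\phi{\varphi}
\def\dra{\dashrightarrow}
\def\isom{\simeq}
\def\moins{\smallsetminus}
\def\wt{\widetilde}
\def\bw#1{{\textstyle\bigwedge^{#1}}}
\def\mat#1{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\DeclareMathOperator{\Gr}{\mathsf{Gr}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
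\DeclareMathOperator{\rank}{rank}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}

\title{Trivectors, Segre threefolds, and hyperk\"ahler eightfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J42, 14J28, 14M15, 14D06, 14E30}

\begin{document}

\begin{abstract}
We construct a new locally complete family of polarized \hk\ eightfolds. A general alternating $3$-form on a $10$-dimensional complex vector space defines a congruence of lines in $\P^9$. We show that the Segre threefolds $\P^1\times\P^2$ ruled by lines of this congruence form the complement of a subset of codimension $2$ in a smooth projective \hk\ variety of $K3^{[4]}$-type, on which the Pl\"ucker class has square $22\cdot 3=66$ and divisibility $6$. A general polarized variety with these invariants arises in this way from an essentially unique $3$-form. These eightfolds are to Debarre--Voisin fourfolds what the Lehn--Lehn--Sorger--van Straten eightfolds are to Beauville--Donagi fourfolds.
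\end{abstract}

\maketitle

\section{Introduction}

We work over $\C$, and $V_m$ always stands for a vector space of dimension $m$. Set $V:=V_{10}$ and let $\sigma\in\bw3V^\vee$ be a {\em trivector}. For $v\in V$, write $\sigma_v$ for the skew-symmetric form $\sigma(v,\cdot,\cdot)$. Three varieties are attached to $\sigma$:
\begin{align*}
K_\sigma&:=\{[V_6]\in\Gr(6,V)\mid \sigma\vert_{V_6}=0\},\\
T_\sigma&:=\{[V_2]\in\Gr(2,V)\mid \sigma(V_2,V_2,V)=0\},\\
P_\sigma&:=\{[v]\in\P(V)\mid \rank(\sigma_v)\le 6\}.
\end{align*}
Assume that $\sigma$ is general. Debarre and Voisin showed in \cite{DV} that $K_\sigma$ is a \hk\ fourfold of $K3^{[2]}$-type, with a Pl\"ucker polarization of square $22$ and divisibility $2$, and that these fourfolds form a locally complete family. The variety $T_\sigma$ is an $8$-dimensional family of lines in $\P(V)$, called the {\em congruence} of $\sigma$, and its fundamental locus $P_\sigma$ is the {\em Peskine sixfold} (\cite{DFMR}).

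We show that $\sigma$ gives rise to a second \hk\ variety. A {\em Segre threefold} in $\P(V)$ is a copy of $\P^1\times\P^2$ embedded by $\cO(1,1)$ in some $\P(V_6)\subset\P(V)$; its {\em rulings} are the lines $\P^1\times\{b\}$. Consider the quasi-projective scheme
\begin{equation}\label{defZ}
Z_\sigma:=\{\text{Segre threefolds in $\P(V)$ all of whose rulings belong to }T_\sigma\},
\end{equation}
and let $H$ be the pullback of the Pl\"ucker class by the map $Z_\sigma\to\Gr(6,V)$ that takes a threefold to its span. Here is our main result.

\begin{theo}\label{main}
Let $\sigma$ be a general trivector. The scheme $Z_\sigma$ is smooth and irreducible of dimension $8$, and the algebra $\bigoplus_{n\ge0}H^0(Z_\sigma,nH)$ is finitely generated. Set
$$M_\sigma:=\Proj\Bigl(\bigoplus_{n\ge0}H^0(Z_\sigma,nH)\Bigr).$$
\begin{itemize}
\item[{\rm(a)}] The variety $M_\sigma$ is a smooth projective \hk\ eightfold of $K3^{[4]}$-type, and it contains $Z_\sigma$ as the complement of a closed subset of codimension $2$.
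\item[{\rm(b)}] The class $H$ extends to a primitive ample class on $M_\sigma$, of square $66$ and divisibility~$6$.
\item[{\rm(c)}] There is a Hodge isometry $H^2(M_\sigma,\Z)_{\rm prim}\isom H^2(K_\sigma,\Z)_{\rm prim}$.
\end{itemize}
\end{theo}

Let $\cM_{\rm DV}:=\P(\bw3V^\vee)/\!\!/\SL(V)$ be the moduli space of trivectors, and let $\cM$ be the moduli space of \hk\ varieties of $K3^{[4]}$-type with a polarization of square $66$ and divisibility $6$. Both have dimension $20$.

\begin{theo}\label{moduli}
The modular map $\cM_{\rm DV}\dra\cM$ that takes $[\sigma]$ to $[(M_\sigma,H)]$ is birational. In particular, the eightfolds $(M_\sigma,H)$ form a locally complete family.
\end{theo}

Few locally complete families of $K3^{[n]}$-type, with $n\ge2$, have a description in terms of projective geometry. There are the fourfolds of \cite{BD,IR,OG1,DV}, the EPW cubes of \cite{IKKR}, and the eightfolds of \cite{LLSvS} (see \cite{GRS} for a family of Kummer type). Moduli spaces of stable objects in the K3 categories of cubic and Gushel--Mukai fourfolds provide many more, less explicit, families (\cite{BLMNPS,PPZ}). They do not include ours, since their general members have transcendental lattices of discriminant $3$ or $4$, whereas here the discriminant is $11$. The existence of an abstract birational map between $\cM_{\rm DV}$ and $\cM$ already follows from the Torelli theorem and \cite{OG2}. What is new is the construction of the eightfold from the trivector.

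Our model is the work of Lehn, Lehn, Sorger, and van Straten, who obtained their eightfolds from twisted cubics on cubic fourfolds. The varieties $M_\sigma$ also have a description in terms of rational curves. It is parallel to the description of double EPW sextics by conics in \cite{IM}.

\begin{theo}\label{conics}
For $\sigma$ general, the variety of conics contained in the Peskine sixfold $P_\sigma$ has an irreducible component which is birationally isomorphic to a $\P^1$-bundle over $M_\sigma$.
\end{theo}

All our statements concern general trivectors; we do not determine the exact locus where they hold.

\subsection{Outline of the proof}

We never write down the symplectic form. Its existence, like the smoothness of $M_\sigma$, comes from a degeneration.

\subsubsection{Kronecker modules \textnormal{(Section \ref{seckron})}}
The scheme $Z_\sigma$ is the zero-locus of a section of a globally generated vector bundle of rank $40$ on the $48$-dimensional variety of Segre threefolds, and its canonical bundle is trivial. We take its closure in a moduli space of Kronecker modules and control this closure in codimension $1$.

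\subsubsection{The boundary divisor \textnormal{(Section \ref{secbound})}}
The boundary contains a single divisor $E$. It is a $\P^1$-bundle over a family of lines of $P_\sigma$, which is itself fibered over $K_\sigma$. It follows that spaces of sections of line bundles on $Z_\sigma$ are finite-dimensional.

\subsubsection{The group $\Sp(4)$ and K3 surfaces of degree $6$ \textnormal{(Section \ref{secsp})}}
Debarre, Han, O'Grady, and Voisin proved in \cite[Section~5.1]{DHOV} that when $\sigma$ tends to the $\Sp(4)$-invariant trivector, $K_\sigma$ tends to the Hilbert square of a K3 surface $S$ of degree $6$. We use their degeneration and their excess bundle method to show that the limit of $Z_\sigma$ has a reduced component which is birationally isomorphic to $S^{[4]}$.

\subsubsection{Minimal models and periods \textnormal{(Sections \ref{sechk} and \ref{secper})}}
By the last two steps and results of Koll\'ar--Laza--Sacc\`a--Voisin and Namikawa, $Z_\sigma$ is birationally isomorphic to a \hk\ manifold. The divisor $E$ identifies its periods with those of $K_\sigma$, and the rest of Theorems~\ref{main} and~\ref{moduli} follows. Theorem~\ref{conics} is proved in Section~\ref{seccon}.

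\section{Segre threefolds and Kronecker modules}\label{seckron}

\subsection{General trivectors}

We will often count dimensions as follows. If each point of a variety of dimension $m$ imposes a condition of codimension $c$ on trivectors, the set of points whose condition is satisfied by a general $\sigma$ has dimension at most $m-c$.

\begin{lemm}\label{general}
A general trivector $\sigma$ has the following properties:
\begin{itemize}
\item[{\rm(a)}] $\rank(\sigma_v)\ge6$ for all nonzero $v\in V$;
\item[{\rm(b)}] there is no $V_3\subset V$ such that $\sigma(V_3,V_3,V)=0$;
\item[{\rm(c)}] there is no flag $V_4\subset V_7\subset V$ such that $\sigma(V_4,V_7,V_7)=0$;
\item[{\rm(d)}] $T_\sigma$ is smooth of dimension $8$, and its lines contained in $P_\sigma$ form a subset of dimension at most $6$.
\end{itemize}
\end{lemm}

\begin{proof}
In (a), (b), and (c), the pair $(m,c)$ is respectively $(9,10)$, $(21,22)$, and $(33,34)$. The variety $T_\sigma$ is the zero-locus of a general section of a globally generated bundle of rank~$8$. If $V_2$ is fixed and $\sigma$ varies subject to $\sigma(V_2,V_2,V)=0$, the pencil $V_2\to\bw2(V/V_2)^\vee$ is arbitrary. The vanishing of its Pfaffian at two given points is therefore a condition of codimension $2$. This proves (d).
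\end{proof}

\subsection{Kronecker modules}

Let $A$ and $B$ be vector spaces with respective bases $(a_1,a_2)$ and $(b_0,b_1,b_2)$. A linear map $x\colon A\otimes B\to V$ amounts to two maps $p:=x(a_1\otimes\cdot)$ and $q:=x(a_2\otimes\cdot)$ from $B$ to $V$, or to a matrix
$$x=\begin{pmatrix}p_0&p_1&p_2\\q_0&q_1&q_2\end{pmatrix}$$
with entries in $V$. By the {\em rank} of $x$, we mean its rank as a linear map $A\otimes B\to V$.

Let $G$ be the ($12$-dimensional) image of $\GL(A)\times\GL(B)$ in $\GL(A\otimes B)$. The map $x$ is {\em stable} if its kernel contains no $2$-dimensional subspace of the form $A\otimes b$ or $a\otimes B'$. By \cite{King}, the group $G$ acts freely on the set of stable maps, and the quotient $N$ is a smooth projective variety of dimension $48$.

Every representation of $G$ defines a vector bundle on $N$. Let $\cU$ be the bundle defined by $A\otimes B$. The class $H:=c_1(\cU^\vee)$ is the GIT polarization, hence is ample. The characters of $G$ are the powers of the determinant of $A\otimes B$. Consequently, a representation of dimension $d$ on which homotheties act with weight $w$ defines a bundle with first Chern class $-\frac{dw}{6}H$.

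The open subset $N^0\subset N$ of injective maps is the variety of Segre threefolds in $\P(V)$; the rulings of $x$ are the lines $\langle p(b),q(b)\rangle$. For any $x$, we let $\Pi_x\subset\bw2V$ be the image of
$$\bw2A\otimes\Sym^2\!B\subset\bw2(A\otimes B).$$
It is spanned by the $p(b)\wedge q(b)$, that is, by the $p_i\wedge q_j+p_j\wedge q_i$. The equations
\begin{equation}\label{eqY}
\forall b\in B\qquad \sigma(p(b),q(b),\cdot)=0
\end{equation}
say that $\sigma$ vanishes on $\Pi_x\wedge V$. They define a closed subscheme $Y_\sigma\subset N$, and $Z_\sigma=Y_\sigma\cap N^0$.

\begin{lemm}\label{orbits}
The maps of rank at least $4$ form seven $\GL(V)$-orbits in $N$. They are listed in Table~\ref{table}, where the $e_i$ are independent vectors and $e_{ij}:=e_i\wedge e_j$.
\end{lemm}

\begin{table}[htb]
\renewcommand\arraystretch{1.5}
\begin{tabular}{|c|c|c|c|c|}
\hline
rank&$x$&basis of $\Pi_x$&$\dim(\text{orbit})$&$\dim(\Pi_x\wedge V)$\\
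\hline
$6$&$\mat{e_1&e_2&e_3\\e_4&e_5&e_6}$&all $p_i\wedge q_j+p_j\wedge q_i$&$48$&$40$\\
\hline
$5$&$\mat{e_1&e_2&e_4\\e_2&e_3&e_5}$&$e_{12},e_{13},e_{23},e_{45},e_{15}-e_{24},e_{25}-e_{34}$&$43$&$40$\\
$5$&$\mat{0&e_4&e_5\\e_1&e_2&e_3}$&$e_{14},e_{15},e_{24},e_{35},e_{25}+e_{34}$&$41$&$34$\\
\hline
$4$&$\mat{e_1&e_2&e_3\\e_2&e_3&e_4}$&$e_{12},e_{13},e_{14},e_{23},e_{24},e_{34}$&$36$&$40$\\
$4$&$\mat{0&e_2&e_3\\e_1&e_3&e_4}$&$e_{12},e_{13},e_{23},e_{24},e_{34}$&$35$&$34$\\
$4$&$\mat{0&e_2&e_3\\e_1&0&e_4}$&$e_{12},e_{13},e_{24},e_{34}$&$34$&$28$\\
$4$&$\mat{0&e_1&e_3\\e_1&e_2&e_4}$&$e_{12},e_{13},e_{34},e_{14}-e_{23}$&$33$&$28$\\
\hline
\end{tabular}
\vspace{3mm}
\caption{Stable maps of rank at least $4$}\label{table}
\end{table}

\begin{proof}
The orbits of maps of rank $r$ correspond to the $G$-orbits of their kernels $J\subset A\otimes B$. A family of kernels of dimension $k$ gives an orbit of dimension $k+10r-12$.

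If $r=5$, the kernel is spanned by a tensor of rank $2$ or $1$, and $k$ is $5$ or $3$.

Assume $r=4$. If the contraction $J\otimes A^\vee\to B$ is surjective, it is determined up to $\GL(B)$ by its kernel, which is spanned by a tensor of rank $2$ or $1$. Accordingly, the line $\P(J)$ misses $\P(A)\times\P(B)$ ($k=8$) or meets it in one point ($k=7$). Otherwise, $J\subset A\otimes B'$ with $\dim(B')=2$. By stability, $\P(J)$ is not contained in the quadric $\P(A)\times\P(B')$, hence is secant ($k=6$) or tangent ($k=5$) to it. These are the last four rows.

If $V_r$ is the image of $x$, we have
$$\dim(\Pi_x\wedge V)=(10-r)\dim(\Pi_x)+\dim(\Pi_x\wedge V_r).$$
The representation $\bw3(A\otimes B)$ is the sum of $\Sym^3\!A\otimes\bw3B$ and of an irreducible representation of dimension $16$. For $r=6$, the space $\Pi_x\wedge V_6$ is the latter, because it is a sum of copies of $A$ under $\SL(A)$. In the other rows, the listed basis shows that $\Pi_x\wedge V_r=\bw3V_r$, except in the third row, where this space is spanned by the nine monomials other than $e_1\wedge e_2\wedge e_3$.
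\end{proof}

Let $N'\subset N$ be the open subset of maps of rank at least $5$, and let $\overline Z_\sigma$ be the closure of $Z_\sigma$ in $N$.

\begin{prop}\label{small}
For $\sigma$ general, $\overline Z_\sigma\moins N'$ has dimension at most $6$.
\end{prop}

\begin{proof}
By Table~\ref{table}, the points of $Y_\sigma$ of rank $4$ form a set of dimension at most $6$. Maps of rank at most $1$ are not stable.

Let $x$ be stable with image $V_3$. We claim that $\Pi_x=\bw2V_3$, so that $x\notin Y_\sigma$ by Lemma~\ref{general}(b). Otherwise, some nonzero skew-symmetric form on $V_3$ vanishes on $\Pi_x$; let $V_1$ be its kernel. The maps $x(\cdot\otimes b)\colon A\to V_3/V_1$ form a vector space of singular $2\times2$ matrices. Their images are therefore contained in a common line, or their kernels contain a common line. The first case contradicts $\rank(x)=3$ and the second contradicts stability.

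Let $x$ be stable with image $V_2$. Then $B$ is a hyperplane in $\Hom(A,V_2)$ which, by stability again, is not tangent to the cone of singular maps. Thus $x=\mat{e_1&e_2&0\\0&e_1&e_2}$ in suitable bases. The maps of rank $2$ therefore form a copy of $\Gr(2,V)$ in $N$, whose scheme-theoretic intersection with $Y_\sigma$ is $T_\sigma$.

Assume that $[V_2]\in T_\sigma$ and $\P(V_2)\not\subset P_\sigma$, and let $\dot x=(\dot p,\dot q)$ be tangent to $Y_\sigma$ at $x$. For $b=s^2b_0+stb_1+t^2b_2$ and $v=se_1+te_2$, we have $p(b)=sv$ and $q(b)=tv$. The linearization of \eqref{eqY} then reads
$$t\dot p(b)-s\dot q(b)\in\Ker(\sigma_v).$$
For general $(s,t)$, this kernel is $V_2$. The tensors $(ta_1-sa_2)\otimes b$ span $\Ker(x)$, hence $\dot x(\Ker(x))\subset V_2$. This means that $\dot x$ is tangent to the locus of maps of rank $2$. The scheme $Y_\sigma$ and its smooth subscheme $T_\sigma$ thus have the same tangent space at $x$. They coincide near $x$, and $x\notin\overline Z_\sigma$. We conclude with Lemma~\ref{general}(d).
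\end{proof}

\subsection{A partial compactification}\label{secpartial}

Let $D\subset N'$ be the orbit of dimension $41$. It is smooth and closed, of codimension $7$. For a point
\begin{equation}\label{pointD}
x=\begin{pmatrix}0&p_1&p_2\\q_0&q_1&q_2\end{pmatrix}
\end{equation}
of $D$, we set
$$V_1:=\C q_0,\qquad V_2:=\langle p_1,p_2\rangle,\qquad V_3:=V_1\oplus V_2.$$
A vector $\dot x$ is tangent to $D$ if and only if $\dot p_0$ lies in $x(A\otimes b_0+a_1\otimes B)=V_3$. The normal space to $D$ at $x$ is therefore $\Hom(\Ker(x),V/V_3)$. Let $\wt N\to N'$ be the blow up of $D$. The points of its exceptional divisor $\wt D$ are the pairs $(x,[t])$, with $x\in D$ and $[t]\in\P(V/V_3)$.

\begin{prop}\label{bundle}
The spaces $\Pi_x\wedge V$, for $x\in N^0$, extend to a subbundle $\cG^\vee$ of rank $40$ of $\bw3V\otimes\cO_{\wt N}$. Its fiber at $(x,[t])\in\wt D$ is $\Pi_x\wedge V+t\wedge q_0\wedge V$, and
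$$\omega_{\wt N}\otimes\det(\cG)\isom\cO_{\wt N}(\wt D).$$
\end{prop}

\begin{proof}
Outside $D$, both $\Pi_x$ and $\Pi_x\wedge V$ have constant dimension (Table~\ref{table}). At the point \eqref{pointD}, the kernel of the map $\bw2A\otimes\Sym^2\!B\to\bw2V$ is spanned by $(a_1\wedge a_2)\otimes b_0^2$. The derivative of its image $p_0\wedge q_0$ in the normal direction $t$ is $t\wedge q_0$. We have
$$q_0\wedge V_3\subset\Pi_x\subset V_2\wedge V.$$
Projecting to the exterior algebra of $V/V_2$, we see that wedge product with $q_0$ induces injections
$$V/V_3\hookrightarrow\bw2V/\Pi_x\qquad\text{and}\qquad\bw2(V/V_3)\hookrightarrow\bw3V/(\Pi_x\wedge V).$$
By the first injection, the spaces $\Pi_x$ extend to a subbundle $\Pi$ of rank $6$ on $\wt N$, with fiber $\Pi_x\oplus\C(t\wedge q_0)$ at $(x,[t])$. By the second, the quotient of the fiber of $\Pi\wedge V$ by $\Pi_x\wedge V$ is $t\wedge(V/V_3)$. Thus $\cG^\vee:=\Pi\wedge V$ has rank $34+6$ along $\wt D$.

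On $N^0$, the bundle $\cG^\vee$ is an extension of $\Pi\otimes(V/\cU)$ by $\Pi\wedge\cU$. We have $c_1(\Pi)=-2H$ and $c_1(\Pi\wedge\cU)=-8H$, hence
$$c_1(\cG^\vee)=4(-2H)+6H-8H=-10H.$$
The tangent bundle of $N$ is the quotient of $\cU^\vee\otimes V$ by the adjoint bundle of $G$, hence $c_1(\omega_N)=-10H$ as well. It follows that $\omega_{\wt N}\otimes\det(\cG)\isom\cO_{\wt N}(a\wt D)$ for some integer $a$.

On a fiber $\P^6$ of $\wt D\to D$, the bundle $\cG^\vee$ is an extension of $T_{\P^6}(-2)$ by a trivial bundle. The degrees of $\det(\cG)$, $\omega_{\wt N}$, and $\wt D$ on this fiber are therefore $5$, $-6$, and $-1$. This gives $a=1$.
\end{proof}

A trivector $\sigma$ defines a section of $\cG$. We let $\wt Z_\sigma\subset\wt N$ be its zero-locus and we set $E:=\wt Z_\sigma\cap\wt D$.

\begin{coro}\label{partial}
Let $\sigma$ be general. The schemes $\wt Z_\sigma$ and $E$ are smooth, of pure dimensions $8$ and $7$ if nonempty, and $\omega_{\wt Z_\sigma}\isom\cO(E)$. The complement of $Z_\sigma\cup E$ in $\wt Z_\sigma$ has dimension at most $3$. The map $\wt Z_\sigma\to Y_\sigma\cap N'$ is bijective, and it identifies $\wt Z_\sigma$ with an open subset of the normalization of $\overline Z_\sigma$ whose complement has codimension at least $2$.
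\end{coro}

\begin{proof}
The bundle $\cG$ is generated by $\bw3V^\vee$. The first assertions therefore follow from Bertini's theorem, adjunction, and Table~\ref{table}. In particular, $Z_\sigma$ is dense in $\wt Z_\sigma$.

If $x\in Y_\sigma\cap D$, the kernel of $\sigma_{q_0}$ contains $V_3$. Its dimension is even, hence equal to $4$ by Lemma~\ref{general}(a); call it $V_4$. The only point of $\wt Z_\sigma$ over $x$ is then $(x,[V_4/V_3])$. The proper map $\wt Z_\sigma\to Y_\sigma\cap N'$ is thus bijective, and it is an isomorphism over $Z_\sigma$. It is therefore the normalization of $\overline Z_\sigma\cap N'$, and Proposition~\ref{small} completes the proof.
\end{proof}

\section{The boundary divisor}\label{secbound}

In this section, $\sigma$ is general. We describe $E$ in terms of the variety
$$\Sigma:=\{V_2\subset V_7\subset V\mid\sigma(V_2,V_7,V_7)=0\}.$$
This variety and its relation with the lines of $P_\sigma$ were studied by Benedetti and Song (\cite{BS}); see \cite{Han} for the Pfaffian cubic surfaces that appear below. We prove what we need.

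\subsection{A fibration in cubic surfaces}

At a point of $\Sigma$, the trivector induces a map
$$\theta\colon V_7\longrightarrow(V_2\otimes V/V_7)^\vee.$$
Let $F\subset\Sigma$ be the open subset where $\theta$ is surjective, that is, has a $1$-dimensional kernel.

\begin{lemm}\label{Sigma}
The variety $\Sigma$ is smooth and irreducible of dimension $6$, and $\Sigma\moins F$ has codimension at least $2$. For each point of $\Sigma$, there is a unique hyperplane $V_6\subset V_7$ on which $\sigma$ vanishes. This defines a surjective morphism $\pi\colon\Sigma\to K_\sigma$ whose general fibers are smooth cubic surfaces in $\P(V/V_6)$.
\end{lemm}

\begin{proof}
The variety $\Sigma$ is the zero-locus of a general section of a globally generated bundle of rank $25$ on a flag variety of dimension $31$. The trivector induced on the $5$-dimensional space $V_7/V_2$ is neither zero nor decomposable, by Lemma~\ref{general}(c). It is therefore the product of a linear form, unique up to a scalar, and of a $2$-form which is nondegenerate on the kernel $V_6/V_2$ of this linear form. This defines $\pi$.

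Conversely, let $[V_6]\in K_\sigma$. The space $V_7=V_6+\C v$ comes from a point of $\Sigma$ if and only if $\sigma_v\vert_{V_6}$ is degenerate, and $V_2$ is then its kernel. So $\pi^{-1}([V_6])$ maps bijectively onto the zero set of the Pfaffian in $\P(V/V_6)$. This set is nonempty and connected, hence $\Sigma$ is connected. When the pair $(\sigma,V_6)$ is general, so is the map $V/V_6\to\bw2V_6^\vee$, and the Pfaffian surface is smooth.

Finally, fix a flag $V_2\subset V_7$ and let $\sigma$ vary subject to $\sigma(V_2,V_7,V_7)=0$. The map $\theta\vert_{V_2}$ is injective unless $\sigma(V_2,V_2,V)=0$, which is a condition of codimension $3$. The restriction of $\theta$ to a complement of $V_2$ is arbitrary. The nonsurjectivity of a map $\C^5\to\C^4$ being a condition of codimension $2$, the assertion on $F$ follows.
\end{proof}

For a vector bundle with fibers $V_i\subset V$, we write $h_i$ for the first Chern class of its dual.

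\begin{prop}\label{E}
The divisor $E$ is a $\P^1$-bundle over $F$. If $R$ is a fiber, $E\cdot R=-1$ and $H\cdot R=1$. Moreover,
\begin{equation}\label{classE}
(H+E)\vert_E=11h_7-6h_6\quad\text{in }\Pic(E).
\end{equation}
\end{prop}

\begin{proof}
Take a point of $F$ and set $V_1:=\Ker(\theta)$. On the line $\ell:=\P(V_2)$, consider the map
$$V_7\otimes\cO_\ell\longrightarrow(V/V_7)^\vee\otimes\cO_\ell(1)$$
given by $\theta$. Its kernel at $[v]$ is contained in $\Ker(\sigma_v)$, which has dimension at most $4$. The map is thus surjective, and its kernel $\cV$ is a bundle of rank $4$ and degree $-3$ with fibers $\Ker(\sigma_v)$. Since $H^0(\ell,\cV)=V_1$, we get $\cV\isom\cO_\ell\oplus\cO_\ell(-1)^{\oplus3}$.

The space $L:=\Hom(\cO_\ell(-1),\cV/V_1)$ is a $3$-dimensional space of maps $V_2\to V_7/V_1$. It contains the nonzero map $\iota$ induced by the inclusion $V_2\subset V_7$. Dualizing the sequence that defines $\cV$ gives $V_7^\vee\isom H^0(\ell,\cV^\vee)$, so the evaluation $L\otimes V_2\to V_7/V_1$ is an isomorphism.

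Let $\bar q\in L\moins\C\iota$. Choose a generator $q_0$ of $V_1$, a basis $(p_1,p_2)$ of $V_2$, and lifts $q_i$ of $\bar q(p_i)$. The matrix \eqref{pointD} has rank $5$ and satisfies \eqref{eqY}. Its class in $Y_\sigma\cap D$ only depends on $[\bar q]\in\P(L/\C\iota)$.

Conversely, let $x\in Y_\sigma\cap D$ be as in \eqref{pointD}. For $v=p(b)$ nonzero, $\Ker(\sigma_v)$ contains the independent vectors $q_0$, $p(b)$, and $q(b)$, hence has dimension $4$. These kernels form a subbundle $\cV\subset V\otimes\cO_\ell$ on $\ell=\P(V_2)$. The quotient $\cQ$ is globally generated and isomorphic to $\cQ^\vee(1)$, hence $\cQ\isom\cO_\ell^{\oplus3}\oplus\cO_\ell(1)^{\oplus3}$. It follows that $\deg(\cV)=-3$ and that the fibers of $\cV$ span a space $V_7$.

If $(v,v')$ is a basis of $V_2$, we have $\sigma(V_2,\Ker(\sigma_v),\Ker(\sigma_{v'}))=0$. By continuity, this also holds when $v=v'$, hence $\sigma(V_2,V_7,V_7)=0$. The vectors $q_0$, $p(b)$, $q(b)$ define a subbundle $\cO_\ell\oplus\cO_\ell(-1)^{\oplus2}$ of $\cV$, with quotient $\cO_\ell(-1)$. Therefore $\Ker(\theta)=H^0(\ell,\cV)=\C q_0$, the flag $V_2\subset V_7$ is in $F$, and $q$ induces an element of $L\moins\C\iota$.

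The two constructions are inverse to each other. With Corollary~\ref{partial}, they give a bijective morphism from $E$ to the $\P^1$-bundle over $F$ with fibers $\P(L/\C\iota)$. It is an isomorphism because both varieties are smooth of pure dimension $7$. Since $\omega_E\isom\cO_E(2E)$, we obtain $E\cdot R=-1$.

Let $J$ be the line bundle on $E$ with fibers $\Ker(x)$ and set $\kappa:=c_1(J)$. The lines $\C a_1\subset A$ and $\C b_0\subset B$ induce a filtration on $\cU\vert_E$ with graded pieces $J$, $V_1$, $V_2$, and $J^\vee\otimes V_1\otimes V_2$. This gives
$$H\vert_E=\kappa+3h_1+2h_2.$$
With the notation of the proof of Corollary~\ref{partial}, we have $\cO_E(E)=J^\vee\otimes(V_4/V_3)$. The bundle $V/V_4$ carries a nondegenerate skew-symmetric form with values in $V_1^\vee$, so that $h_4=3h_1$ and
$$E\vert_E=-\kappa-2h_1+h_2.$$
Thus $(H+E)\vert_E=h_1+3h_2$. The isomorphism $V_7/V_1\isom(V_2\otimes V/V_7)^\vee$ gives $h_1=3h_2-h_7$. The nondegenerate skew-symmetric form on $V_6/V_2$ with values in $(V_7/V_6)^\vee$ gives $h_2=2h_7-h_6$. This proves \eqref{classE}, which implies $H\cdot R=1$.
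\end{proof}

\subsection{Sections of line bundles on $Z_\sigma$}

\begin{coro}\label{finite}
The variety $Z_\sigma$ is smooth and irreducible of dimension $8$, with trivial canonical bundle. Every line bundle on $Z_\sigma$ has a finite-dimensional space of sections, and $H^0(Z_\sigma,\cO_{Z_\sigma})=\C$.
\end{coro}

\begin{proof}
The union of the $\wt Z_\sigma\times\{\sigma\}$ is a vector bundle over $\wt N$, hence is irreducible. Monodromy therefore acts transitively on the connected components of the smooth scheme $\wt Z_\sigma$. Exactly one of them meets the nonempty irreducible divisor $E$, so there is only one.

A line bundle on $Z_\sigma$ extends to a line bundle $\cL$ on $\wt Z_\sigma$, and its space of sections is the union of the spaces $H^0(\wt Z_\sigma,\cL(nE))$. Each of these is finite-dimensional, by the last assertion of Corollary~\ref{partial}. If $n>\cL\cdot R$, the bundle $\cL(nE)$ has negative degree on the fibers $R$, hence its sections vanish on $E$. The sequence is thus stationary from $n=\cL\cdot R$ on. When $\cL$ is trivial, its limit is $H^0(\wt Z_\sigma,\cO)=\C$.
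\end{proof}

\section{The $\Sp(4)$-invariant trivector}\label{secsp}

In this section, $V_4$ is a symplectic vector space and $V=\mathfrak{sp}(V_4)=\Sym^2\!V_4$. With the Killing form, we define
$$\sigma_0(u,v,w):=\langle[u,v],w\rangle.$$
Up to a scalar, this is the trivector of \cite[Section~5.1]{DHOV}. Equations \eqref{eqY} become $[p(b),q(b)]=0$.

Let $Q\subset\P^4$ be the smooth quadric threefold of Lagrangian planes $L\subset V_4$. For each of them, $\Sym^2\!L$ is a $3$-dimensional abelian subalgebra of $V$. Restriction to $\bw3(\Sym^2\!L)=(\bw2L)^{\otimes3}$ defines a map
\begin{equation}\label{cubic}
\bw3V^\vee\longrightarrow H^0(Q,\cO_Q(3)).
\end{equation}
It is nonzero and equivariant, with irreducible target, hence it is surjective. A general trivector $\sigma'$ thus cuts out on $Q$ a smooth K3 surface $S$ of degree $6$.

\subsection{Four points on a quadric threefold}

The smooth hyperplane sections of $Q$ correspond to the unordered decompositions $V_4=C\oplus C'$ into orthogonal symplectic planes. Such a section consists of the planes $\langle u,u'\rangle$, with $([u],[u'])\in\P(C)\times\P(C')$. The decomposition induces
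$$V=\gs\oplus\gs'\oplus\gm,\qquad\gs:=\Sym^2\!C,\quad\gs':=\Sym^2\!C',\quad\gm:=C\otimes C',$$
where $\gs$ and $\gs'$ are commuting copies of $\mathfrak{sl}(2)$.

Let $U\subset Q^{(4)}$ be the open set of quadruples $\{L_1,\dots,L_4\}$ that span a hyperplane transverse to $Q$ and have no two points on a line of $Q$. Write $L_i=\langle u_i,u'_i\rangle$. The $[u_i]$ are distinct, and so are the $[u'_i]$. There is thus an isomorphism $q\colon\gs\to\gs'$, unique up to a scalar, that maps each $[u_i^2]$ to $[u_i^{\prime2}]$. Take $B=\gs$ and let $p$ be the inclusion of $\gs$ in $V$. The pair $x=(p,q)$ is a point of $Z_{\sigma_0}$, and we obtain a morphism $j\colon U\to Z_{\sigma_0}$.

The endomorphisms of $\gm$ defined by $p(b)$ and $q(b)$ commute. Their squares are homotheties, whose ratios $\alpha(b)$ and $\beta(b)$ are nondegenerate quadratic forms on $B$. These forms are not proportional: otherwise, $q$ would come from an isomorphism $\P(C)\isom\P(C')$, and the $L_i$ would lie on its graph, which is a plane section of $Q$.

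\begin{prop}\label{excess}
The morphism $j$ is an open embedding of $U$ into the scheme $Z_{\sigma_0}$. At the point $j(\{L_1,\dots,L_4\})$, the cokernel of $d\sigma_0\colon T_N\to\cG$ is the quotient $\bigoplus_{i=1}^4\bw3(\Sym^2\!L_i)^\vee$ of $\bw3V^\vee$.
\end{prop}

\begin{proof}
The point $x$ determines the Lie algebra $\gs\oplus\gs'$, its two simple ideals, and $q$ up to a scalar. The points $[u_i^2]$ form the intersection of the conics $\alpha=0$ and $\beta=0$. Hence $j$ is injective.

The tangent space to $Z_{\sigma_0}$ at $x$ is the quotient, by the Lie algebra of $G$, of the space of solutions of
$$[\dot p(b),q(b)]+[p(b),\dot q(b)]=0.$$
The components $\dot p_\gs$ and $\dot q_{\gs'}$ are arbitrary. The $\gs$-component of the equation says that $\dot q_\gs(b)$ is proportional to $p(b)$ for all $b$, that is, $\dot q_\gs\in\C p$. Similarly, $\dot p_{\gs'}\in\C q$.

The $\gm$-component is the identity $p\cdot\dot q_\gm=q\cdot\dot p_\gm$ between polynomial maps $B\to\gm$. Applying $pq$, we get $\alpha\,(q\cdot\dot q_\gm)=\beta\,(p\cdot\dot p_\gm)$. Since $\alpha$ and $\beta$ are coprime, there is a constant $m\in\gm$ such that $p\cdot\dot p_\gm=\alpha m$ and $q\cdot\dot q_\gm=\beta m$. Equivalently, $\dot p_\gm=p\cdot m$ and $\dot q_\gm=q\cdot m$.

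The tangent space therefore has dimension $18+2+4-12=12$, which is the dimension of $U$. It follows that $Z_{\sigma_0}$ is smooth along $j(U)$, that $j$ is an open embedding, and that $d\sigma_0$ has rank $36$.

The line $\bw3(\Sym^2\!L_i)$ is spanned by $\tau_i:=p(u_i^2)\wedge q(u_i^2)\wedge u_iu'_i$, which belongs to $\Pi_x\wedge V=\cG_x^\vee$. The $\tau_i$ have independent images in $\Pi_x\otimes\gm$, because the squares of four points of a smooth conic are independent in $\Sym^2\!B\isom\Pi_x$. They vanish on the image of $d\sigma_0$, because $u_iu'_i$ commutes with both $p(u_i^2)$ and $q(u_i^2)$. Since the cokernel has dimension $4$, they form a basis of its dual.
\end{proof}

\subsection{Degenerations and excess bundles}

Let $\sigma'$ be general and set $\sigma_t:=\sigma_0+t\sigma'$. Let $\cX\subset N\times\C$ be the irreducible closed subvariety whose fiber over a general $t$ is $\overline Z_{\sigma_t}$.

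\begin{prop}\label{limit}
The central fiber of $\cX\to\C$ has a component of multiplicity $1$ which is birationally isomorphic to $S^{[4]}$.
\end{prop}

\begin{proof}
We follow \cite[Section~4.2]{DHOV}. Near a point of $j(U)$, trivialize $\cG$ so that the first $36$ coordinates of $\sigma_0$ have independent differentials. The first $36$ coordinates of $\sigma_t$ define a subvariety of $N\times\C$ which is smooth over $\C$, with central fiber open in $j(U)$.

On this subvariety, the last four coordinates are divisible by $t$. Their quotients by $t$ restrict, on the central fiber, to the image of $\sigma'$ in the cokernel of $d\sigma_0$. By Proposition~\ref{excess}, this image consists of the values at $L_1,\dots,L_4$ of the equation of $S$ given by \eqref{cubic}. It vanishes transversely along $S^{(4)}\cap U$, which is dense in $S^{(4)}$.

The four quotients therefore define a variety which is smooth of relative dimension $8$ over $\C$, whose fibers over $t\ne0$ are contained in $Z_{\sigma_t}$, and whose central fiber is open in $S^{(4)}$. Locally, this variety is $\cX$.
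\end{proof}

\section{The hyperk\"ahler eightfold}\label{sechk}

\subsection{A criterion}

The main results of \cite{KLSV} assume that the general fiber of a degeneration is \hk. The following variant, obtained with the same tools, proves that it is.

\begin{prop}\label{criterion}
Let $\cX\to C$ be a surjective projective morphism from a variety to a smooth curve, with irreducible general fibers, and let $0\in C$. Assume that
\begin{itemize}
\item[{\rm(a)}] the fiber $\cX_0$ has a component of multiplicity $1$ which is birationally isomorphic to a projective \hk\ manifold $X$;
\item[{\rm(b)}] a general fiber contains a smooth dense open subset $Z$ with trivial canonical bundle, on which all line bundles have finite-dimensional spaces of sections.
\end{itemize}
Then, for $t\neq 0$ close to $0$, the fiber $\cX_t$ is birationally isomorphic to a projective \hk\ manifold which is deformation equivalent to $X$.
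\end{prop}

\begin{proof}
After a finite base change and a birational modification, we may assume that the family is semistable; its central fiber still has a component birationally isomorphic to $X$. The number $h^0(\cX_t,\omega_{\cX_t})$ is then constant, hence positive.

Let $\widehat Z$ be a smooth projective compactification of $Z$. For any line bundle $\cL$ on $\widehat Z$ and all $n$, we have
$$h^0(\widehat Z,\omega_{\widehat Z}^{\otimes n}\otimes\cL)\le h^0(Z,\cL)<\infty.$$
The canonical class of $\widehat Z$ is thus effective, of numerical dimension $0$ in Nakayama's sense. By \cite{Druel,Gongyo}, such a variety has a minimal model with torsion canonical class.

A family whose very general fibers have good minimal models has a relative good minimal model, which is reached by the minimal model program with scaling (\cite[Theorem~2.12 and Corollary~2.9]{HX}). Let $\cX'\to C$ be this model; its canonical class is numerically trivial over $C$. We now argue as in the proof of \cite[Theorem~1.1]{KLSV}. The pair $(\cX',\cX'_0)$ is dlt. The component birationally isomorphic to $X$ is not uniruled, hence is not contracted. By adjunction, it would be uniruled if it met another component of $\cX'_0$ or had a noncanonical singularity. So $\cX'_0$ is irreducible and birationally isomorphic to $X$, with canonical singularities and numerically trivial canonical class.

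Let $X'\to\cX'_0$ be a $\Q$-factorial terminalization. The minimal models $X$ and $X'$ are connected by flops (\cite{Kawamata}), and flops of symplectic varieties preserve smoothness (\cite{Nam2}). Thus $X'$ is a \hk\ manifold and a symplectic resolution of $\cX'_0$. It is deformation equivalent to $X$ by \cite[Theorem~4.6]{Huy}.

By \cite[Theorem~2.2]{Nam1}, the map from the Kuranishi space of a symplectic resolution to that of the projective symplectic variety it resolves is finite and surjective. For small $t$, the variety $\cX'_t$ is therefore the bimeromorphic image of a small deformation of $X'$. This deformation is K\"ahler and Moishezon, hence projective.
\end{proof}

\subsection{The compactification of $Z_\sigma$}

The next result contains Theorem~\ref{main}(a).

\begin{theo}\label{family}
There are a dense open subset $\Omega\subset\bw3V^\vee$ and a smooth projective family $(M_\sigma)_{\sigma\in\Omega}$ of \hk\ varieties of $K3^{[4]}$-type with the following properties:
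\begin{itemize}
\item[{\rm(a)}] $Z_\sigma$ is the complement in $M_\sigma$ of a closed subset of codimension $2$;
\item[{\rm(b)}] $H$ extends to a primitive ample class on $M_\sigma$, so that $\bigoplus_nH^0(Z_\sigma,nH)$ is finitely generated, with $\Proj$ equal to $M_\sigma$;
\item[{\rm(c)}] the spaces $H^2(M_\sigma,\Q)_{\rm prim}$ and $H^2(K_\sigma,\Q)_{\rm prim}$ form isomorphic variations of Hodge structures on $\Omega$.
\end{itemize}
\end{theo}

\begin{proof}
By Corollary~\ref{finite} and Proposition~\ref{limit}, we may apply Proposition~\ref{criterion} to the family $\cX\to\C$ of Section~\ref{secsp}. Choose $\sigma'$ and a small $t$ very general, and set $\sigma:=\sigma_t$. The coordinates of $\sigma$ are algebraically independent, $K_\sigma$ has Picard number $1$, and there is a birational map
$$\phi\colon\wt Z_\sigma\dra M$$
to a projective \hk\ manifold of $K3^{[4]}$-type. Let $\eta$ be the symplectic form of $M$.

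\medskip\noindent{\em The image of $E$.}
The form $\phi^*\eta^4$ is a nonzero section of $\omega_{\wt Z_\sigma}\isom\cO(E)$. Since $H^0(Z_\sigma,\cO)=\C$, its divisor is $E$. The discrepancy of $E$ over the smooth variety $M$ is therefore $1$, which forces $\phi(E)$ to have codimension $2$. As $\dim(\phi(E))=6>4$, the pullback of $\eta$ to $E$ is nonzero.

\medskip\noindent{\em The Picard number of $M$.}
Let $\widehat E$ be a smooth projective model of $E$ with morphisms to $M$ and to $K_\sigma$. The general fibers of the second morphism are rational (Lemma~\ref{Sigma} and Proposition~\ref{E}), hence $H^{2,0}(\widehat E)$ is the pullback of $H^{2,0}(K_\sigma)$. It is thus also the pullback of $H^{2,0}(M)$.

The transcendental parts of $H^2(M,\Q)$ and $H^2(K_\sigma,\Q)$ are simple Hodge structures. They therefore both map isomorphically onto the smallest Hodge substructure of $H^2(\widehat E,\Q)$ whose complexification contains $H^{2,0}(\widehat E)$. The second one has rank $22$ and $b_2(M)=23$. It follows that $\Pic(M)=\Z h$, with $h$ ample.

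\medskip\noindent{\em The embedding of $Z_\sigma$.}
Let $Z'\subset Z_\sigma$ be the open subset where $\phi$ is defined; its complement has codimension at least $2$. The form $\phi^*\eta^4$ does not vanish on $Z'$, so the birational morphism $Z'\to M$ is an open embedding. If its image missed a divisor, this divisor would be ample and $Z'$ would carry nonconstant regular functions, contradicting Corollary~\ref{finite}.

The varieties $Z_\sigma$ and $M$ are thus isomorphic in codimension $1$, and $H=mh$ for some $m>0$. We obtain $H^0(Z_\sigma,nH)=H^0(M,nmh)$ for all $n$, hence $M=\Proj(\bigoplus_nH^0(Z_\sigma,nH))$. Since $H$ is ample on $Z_\sigma$, the canonical map from $Z_\sigma$ to this scheme is an open embedding. Its complement has codimension at least $2$ and contains $\phi(E)$.

\medskip\noindent{\em The class $H$ is primitive.}
For some integer $c$, the class $H+cE$ is divisible by $m$ in $\Pic(\wt Z_\sigma)$. Its degree on $R$ is $1-c$, so we may take $c=1$. An $m$-th root of $H+E$ has degree $0$ on $R$, and its restriction to $E$ comes from $\Pic(F)=\Pic(\Sigma)$. By \eqref{classE}, the class $11h_7-6h_6$ is divisible by $m$ in $\Pic(\Sigma)$.

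This class has degree $11$ on a line in a general fiber of $\pi$, hence $m$ is $1$ or $11$. If $m=11$, then $h_6$ is divisible by $11$ in $\Pic(\Sigma)$, and so is $\pi_*(h_7^2h_6)=3h_6$ in $\Pic(K_\sigma)$. This is impossible, because $h_6$ has square $22$. Hence $m=1$.

\medskip\noindent{\em Conclusion.}
The pair $(Z_\sigma,H)$ is defined over the field $k$ generated over $\overline\Q$ by the coordinates of $\sigma$, which is the function field of the space of trivectors. Since spaces of sections commute with field extensions, the variety $M$, the embedding $Z_\sigma\subset M$, and the ample extension of $H$ are defined over $k$. They spread out over a dense open subset $\Omega$, and this proves (a) and (b). The variety $\widehat E$ and its two morphisms may also be chosen over $k$. After shrinking $\Omega$, the two variations in (c) map to the variation $H^2(\widehat E,\Q)$. These maps are injective with the same image at $\sigma$, hence everywhere.
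\end{proof}

\section{Moduli spaces and period maps}\label{secper}

The primitive lattice of a Debarre--Voisin fourfold is
$$\Lambda_0\isom U^{\oplus2}\oplus E_8(-1)^{\oplus2}\oplus\begin{pmatrix}-2&1\\1&-6\end{pmatrix},$$
where $U$ now denotes the hyperbolic plane. Its discriminant group is $\Z/11\Z$. The period space $\cF$ is the quotient of the bounded symmetric domain of $\Lambda_0$ by the group $O^+(\Lambda_0)$ of isometries that preserve this domain. O'Grady proved in \cite{OG2} that the period map
\begin{equation}\label{period}
\cM_{\rm DV}\dra\cF
\end{equation}
of the fourfolds $K_\sigma$ is birational.

We will also use Eichler's criterion (see \cite{GHS}). In an even lattice that contains $U^{\oplus2}$, two primitive vectors $v$ and $v'$ are in the same $O^+$-orbit if they have the same square and if $v/\mathrm{div}(v)$ and $v'/\mathrm{div}(v')$ have the same class in the discriminant group.

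\subsection{The polarization}

\begin{lemm}\label{lattices}
Every $O^+(\Lambda_0)$-stable lattice $\Lambda'\subset\Lambda_0\otimes\Q$ of rank $22$ is a rational multiple of $\Lambda_0$ or of $\Lambda_0^\vee$.
\end{lemm}

\begin{proof}
Call {\em roots} the vectors of square $-2$ in $\Lambda_0$. They have divisibility $1$, hence form a single orbit. They also generate $\Lambda_0$. Indeed, let $(e,f)$ be the standard basis of a summand $U$. If $r\in U^\perp$ is a root, so are $r+e$ and $r+f$; and for any $y\in U^\perp$, the vector $y+e+nf$ is a root for a suitable integer $n$.

Rescale $\Lambda'$ so that $\Lambda'\cdot r=\Z$ for one root $r$, hence for all. Then $\Lambda'\subset\Lambda_0^\vee$. Applying the reflection in $r$ to a vector $y\in\Lambda'$ such that $y\cdot r=1$, we get $r\in\Lambda'$. Thus $\Lambda_0\subset\Lambda'\subset\Lambda_0^\vee$, and the index $11$ is prime.
\end{proof}

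\begin{proof}[End of the proof of Theorem~\ref{main}]
The general fibers of $\Omega\to\cF$ are irreducible, because \eqref{period} is birational. The monodromy group of the family $(K_\sigma)_{\sigma\in\Omega}$ therefore generates $O^+(\Lambda_0)$ together with $-1$. By Theorem~\ref{family}(c), the group $\Lambda':=H^2(M_\sigma,\Z)_{\rm prim}$ is an $O^+(\Lambda_0)$-stable lattice in $\Lambda_0\otimes\Q$. We may rescale the identification so that it is $\Lambda_0$ or $\Lambda_0^\vee$. Its Beauville--Bogomolov form is invariant, of signature $(2,20)$, hence is $c$ times the form of $\Lambda_0$, for some positive rational number $c$.

The lattice $\Lambda'$ embeds primitively, with corank $2$, in the unimodular Mukai lattice. Its discriminant group is thus generated by two elements. If $\Lambda'=\Lambda_0^\vee$, integrality gives $c\in11\Z$, and this group contains $(\Z/11\Z)^{21}$, which is impossible. So $\Lambda'=\Lambda_0$, the number $c$ is an integer, and the discriminant group contains $(\Z/c\Z)^{22}$. It follows that $c=1$, which proves (c).

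Let $2d$ be the square of the primitive class $H$ and let $\gamma$ be its divisibility. The lattice $H^2(M_\sigma,\Z)$ has discriminant group $\Z/6\Z$. Hence $\gamma$ divides $6$, and the discriminant group of $H^\perp$ has order $12d/\gamma^2$. This order being $11$, we get $\gamma=6$ and $2d=66$, which proves~(b).
\end{proof}

\subsection{Proof of Theorem~\ref{moduli}}

Let $\Lambda=U^{\oplus3}\oplus E_8(-1)^{\oplus2}\oplus\Z\delta$, with $\delta^2=-6$, be the $K3^{[4]}$-lattice. The monodromy group of varieties of $K3^{[4]}$-type is $O^+(\Lambda)$ (\cite[Lemma~9.2]{Markman}). If $h\in\Lambda$ has square $66$ and divisibility $6$, the class of $h/6$ is one of the two generators of the discriminant group, and these are exchanged by the reflection in $\delta$. By Eichler's criterion, such vectors form a single $O^+(\Lambda)$-orbit. The space $\cM$ is therefore irreducible (\cite[Section~7]{Markman}).

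The elements of $O^+(\Lambda_0)$ that act trivially on the discriminant group of $\Lambda_0\isom h^\perp$ extend to elements of $O^+(\Lambda)$ that fix $h$. Together with $-1$, they generate $O^+(\Lambda_0)$. The period space of $\cM$ is thus $\cF$, and the period map $\cM\to\cF$ is an open embedding by the Torelli theorem of Verbitsky and Markman (\cite[Theorem~1.10]{Markman}). By Theorem~\ref{main}(c), its composition with the modular map $\cM_{\rm DV}\dra\cM$ is the birational map \eqref{period}. This proves the theorem.\qed

\section{Conics on the Peskine sixfold}\label{seccon}

Let $\cQ$ be the tautological quotient bundle on $\P(V)$. The forms $\sigma_v$ define a section of $(\bw2\cQ^\vee)(1)$, whose fourth exterior power is a section $s$ of $(\bw8\cQ^\vee)(4)\isom\cQ(3)$. The Peskine sixfold $P_\sigma$ is the zero-locus of $s$. At any other point $[v]$, the vector $s([v])$ spans $\Ker(\sigma_v)/\C v$.

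\begin{proof}[Proof of Theorem~\ref{conics}]
A Segre threefold contains a pencil of planes. These pencils form a $\P^1$-bundle $\mathcal{P}\to Z_\sigma$.

We first check that a general plane of $\mathcal{P}$ is not contained in $P_\sigma$. The variety of triples made of a trivector, a point of $Z_\sigma$, and one of its planes is irreducible, so one example is enough. For the points of $Z_{\sigma_0}$ constructed in Section~\ref{secsp} and for $b$ general, the endomorphism $v=p(b)+q(b)$ of $V_4$ has distinct eigenvalues $\pm\sqrt{\alpha(b)}$ and $\pm\sqrt{\beta(b)}$. The kernel of $(\sigma_0)_v$, which is the centralizer of $v$, then has dimension $2$.

Let $\P(V_3)$ be a plane which is not contained in $P_\sigma$, and let $\iota\colon V_3\to V$ be the inclusion. We have
$$H^0(\P(V_3),\cQ(1))=\Hom(V_3,V)/\C\iota.$$
If the plane lies on a Segre threefold of $Z_\sigma$, the rulings of this threefold are the lines $\langle v,\psi(v)\rangle$, for a map $\psi\colon V_3\to V$ which is well defined up to scalars and multiples of $\iota$. The corresponding section of $\cQ(1)$ vanishes nowhere and takes its values in $\Ker(\sigma_v)/\C v$. Hence $s\vert_{\P(V_3)}=f\psi$ for a nonzero quadratic form $f$, and $\P(V_3)\cap P_\sigma$ is the conic $f=0$.

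Conversely, if $P_\sigma$ contains a conic $f=0$ of the plane $\P(V_3)$, the section $\psi:=s/f$ of $\cQ(1)$ is regular on this plane, and $\sigma(v,\psi(v),\cdot)=0$ for all $v\in V_3$. Under the open condition $\dim(V_3+\psi(V_3))=6$, the pair $(\iota,\psi)$ defines a point of $Z_\sigma$ and one of its planes.

These two constructions are inverse to each other. They identify a dense open subset of $\mathcal{P}$ with an open subset of the variety of conics contained in $P_\sigma$.
\end{proof}

\end{document}
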